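# Heat kernels on finite unions of Harnack spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a graph or a complete manifold that is a union of finitely many uniform domains, each satisfying volume doubling and the Poincaré inequality. We prove matching upper and lower bounds for the heat kernel of $M$, at all points and all times, in terms of volumes and exit probabilities of balls. No compactness, transience or symmetry is assumed of the sets along which the pieces meet. As a consequence we prove the conjecture of Grigor'yan, Ishiwata and Saloff-Coste on the heat kernel of manifolds with ends. We also obtain explicit bounds for book-like graphs with recurrent pages, and for the "cross" left open by Dautenhahn and Saloff-Coste.

## 1. Introduction

### 1.1 Previous results

A graph or manifold has two-sided Gaussian heat kernel bounds exactly when it satisfies volume doubling and the Poincaré inequality [9, 19]. Call such a space *Harnack*. Gluing several Harnack spaces usually destroys these properties, and the problem is to estimate the heat kernel of the result.

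**Compact gluing sets.** Let $M=M_1\#\cdots\#M_\ell$ be a connected sum of Harnack manifolds, with central point $o$. Let $V_i(r)$ be the volume of the ball of radius $r$ about a base point $o_i\in M_i$, and put
$$H_i(r)=1+\Big(\int_1^r\frac{s\,ds}{V_i(s)}\Big)_+ .$$
Assume that each parabolic $M_i$ has *relatively connected annuli* (RCA): for large $r$, any two points at distance $r$ from $o_i$ are joined by a path in $B(o_i,Cr)\setminus B(o_i,r/C)$.

Grigor'yan and Saloff-Coste [15] found sharp bounds when $M$ is non-parabolic. Grigor'yan, Ishiwata and Saloff-Coste conjectured [13, §2] that in all cases
$$p_t(o,o)\approx\frac{\min_i H_i(\sqrt t)^2}{\min_i V_i(\sqrt t)H_i(\sqrt t)^2}.\tag{1.1}$$
For parabolic $M$ they proved this under regularity and ordering assumptions on the $V_i$ [11, 13]. In [12] they gave examples with oscillating volumes for which they could prove only the upper bound.

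**Non-compact gluing sets.** Grigor'yan and Ishiwata [10] treated two copies of $\mathbb R^n$ glued along a surface of revolution. Dautenhahn and Saloff-Coste developed hitting estimates [6] and Faber–Krahn inequalities [7] for graphs glued along an infinite "spine". They obtained two-sided bounds in [8] under two main restrictions:

- the graph is *book-like*: every spine vertex is close to every page;
- every page is *uniformly $S$-transient*: the walk avoids the spine forever with probability bounded below.

They also treat two examples with a recurrent piece. They leave open the simplest graph that is not book-like, and the analogous problem for manifolds.

### 1.2 The main theorem

Fix $A\ge2$. The space $(M,d,\mu)$, with process $X_t$ and heat kernel $p_t$, is one of the following.

- **A graph.** It is infinite and connected, with symmetric conductances $\mu_{xy}$ and vertex measure $\mu$. At each integer time the walk moves from $x$ to a neighbour $y$ with probability $\mu_{xy}/\mu(x)$, and otherwise stays at $x$. These probabilities, including that of staying, are at least $1/A$. Put $\mathcal E_S(f)=\sum\mu_{xy}|f(x)-f(y)|^2$, summed over the edges in $S$.
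- **A manifold.** It is a complete connected weighted Riemannian manifold, and $X_t$ is generated by the weighted Laplacian. Put $\mathcal E_S(f)=\int_S|\nabla f|^2d\mu$.

Balls are open, and $\tau_U$ is the first exit time from $U$.

**Definition.** A *page* is a closed unbounded set $P\subset M$ with the following properties, for all $x,y\in P$, all $r>0$ and all locally Lipschitz $f$.

- **(U)** There is a path $\gamma:[0,l]\to P$ from $x$ to $y$, parametrized by length, with $l\le A\,d(x,y)$ and $d(\gamma(s),M\setminus P)\ge\min(s,l-s)/A$.
- **(VD)** $\mu(P\cap B(x,2r))\le A\,\mu(P\cap B(x,r))$.
- **(PI)** $\inf_{a}\int_{P\cap B(x,r)}|f-a|^2d\mu\le Ar^2\,\mathcal E_{P\cap B(x,Ar)}(f)$.

Our only hypothesis is that **$M=P_1\cup\dots\cup P_\ell$ is a finite union of pages**. The pages may overlap.

On a graph, a bounded neighbourhood of a page is again a page: (U) is immediate, and (VD) and (PI) are stable under rough isometry [4]. So spines of bounded width are allowed.

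Put $\delta_i(x)=d(x,M\setminus P_i)$. Let $V_i(x,r)=\mu(P_i\cap B(x_i,r))$, where $x_i$ is a point of $P_i$ nearest to $x$. With $\kappa=1/(16A)$, define
$$\omega_i(x,R)=\mathbb P_x\big(\delta_i(X_{\tau_{B(x,R)}})\ge\kappa R\big).$$
This is the probability of leaving $B(x,R)$ well inside page $i$.

**Theorem 1.** *For $b>0$ let*
$$S_b(t,x,y)=\sup_{R\ge\sqrt t\vee d(x,y)}e^{-bR^2/t}\sum_{i=1}^\ell\frac{\omega_i(x,R)\,\omega_i(y,R)}{V_i(x,R)}.$$
*There are $c,C>0$, depending only on $A$ and $\ell$, such that*
$$c\,S_C(t,x,y)\le p_t(x,y)\le C\,S_c(t,x,y)$$
*for all $x,y\in M$ and $t>0$. On graphs, $t$ is an integer with $t\ge d(x,y)$.*

The supremum allows for a detour of length $R>\sqrt t$ to a place where two pages are better connected.

Theorem 1 reduces the heat kernel to the time-independent quantities $\omega_i$. We do not claim a closed formula for them in every case, but we compute them in the three situations below.

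### 1.3 Explicit consequences

We write $\approx$ for two-sided bounds up to constants. We write $\asymp$ when the constant in the exponential may also differ on the two sides.

**Theorem 2.** *The conjecture (1.1) holds for all $t>0$.*

*More precisely, suppose all $M_i$ are Harnack and satisfy RCA. Put $H=\min_iH_i$ and $|x|=1+d(o,x)$. Let $x$ lie in end $j$, with $j$ arbitrary if $x$ is in the central part. Then Theorem 1 holds for $t\ge1$ with $\omega_i$ replaced by*
$$\tilde\omega_i(x,R)=\frac1{H_i(R)}\Big(\mathbf 1_{i=j}H_j(|x|)+\frac{H(R)}{H_j(R)}\int_{|x|}^{2R}\frac{s\,ds}{V_j(s)}\Big)\qquad(R\ge|x|),$$
*and $\tilde\omega_i(x,R)=\mathbf 1_{i=j}$ for $R<|x|$.*

Next let $M$ be a graph, and let $K$ be a set of vertices such that the components $\Gamma_1,\dots,\Gamma_\ell$ of $M\setminus K$ are pages, with $\ell\ge2$. Suppose every $v\in K$ is within distance $D$ of every $\Gamma_i$. Let $h_i$ be the *harmonic profile* of $\Gamma_i$: it is positive and harmonic in $\Gamma_i$, and zero elsewhere.

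Call this book *balanced* if the profiles can be normalized so that $h_i(z)\approx h_j(z')$ whenever $z\in\Gamma_i$ and $z'\in\Gamma_j$ are within distance $D$ of a common vertex of $K$. This holds:

- for uniformly $S$-transient pages, where $h_i\approx1$ by [6];
- whenever $K$ is finite;
- for lattices glued along a common coordinate subspace of any positive codimensions, where the profiles are invariant under translation along $K$.

Put $|x|=d(x,K)+D$ and
$$H_i(x,r)=\max_{B(x,r+|x|)}h_i,\qquad H=\min_iH_i,\qquad\sigma(v)=\mu(v)\max_{d(z,v)\le D}h_1(z)\quad(v\in K).$$
Regard $\sigma$ as a measure on $K$. Set $\Psi(x,R)=1$ for $x\in K$, and
$$\Psi(x,R)=h_j(x)\int_{|x|}^{2R}\frac{\sigma(B(x,s))\,s\,ds}{H_j(x,s)^2V_j(x,s)}\qquad(x\in\Gamma_j).$$

**Theorem 3.** *For a balanced book, Theorem 1 holds with $\omega_i$ replaced by*
$$\tilde\omega_i(x,R)=\frac{h_i(x)+H(x,R)\Psi(x,R)}{H_i(x,R)}\qquad(R\ge|x|),$$
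*and $\tilde\omega_i(x,R)=\mathbf 1_{\Gamma_i}(x)$ for $R<|x|$. In particular, for $x,y\in K$ and $t\ge 1\vee d(x,y)$,*
$$p_t(x,y)\asymp\frac{\min_iH_i(x,\sqrt t)^2}{\min_iV_i(x,\sqrt t)H_i(x,\sqrt t)^2}\;e^{-d(x,y)^2/t}.\tag{1.2}$$

Finally, the *cross* of [7, 8] is built from $\mathbb Z^5$ and two of its coordinate axes $L_1,L_2$. Identify $L_1$ with an axis of $\mathbb Z^4$ and $L_2$ with an axis of $\mathbb Z^6$, and take the lazy simple random walk. With $a_k=1+d(x,L_k)$, define:

| | $\psi_4(x)$ | $\psi_5(x)$ | $\psi_6(x)$ |
|---|---|---|---|
| $x\in\mathbb Z^4$ | $1$ | $a_1^{-1}$ | $a_2^{-2}$ |
| $x\in\mathbb Z^5$ | $a_1^{-2}$ | $1$ | $a_2^{-2}$ |
| $x\in\mathbb Z^6\setminus L_2$ | $a_1^{-2}a_2^{-3}+a_1^{-4}$ | $a_2^{-3}$ | $1$ |

**Theorem 4.** *On the cross, for $t\ge1\vee d(x,y)$,*
$$p_t(x,y)\asymp\sum_{i=4}^6\frac{\psi_i(x)\psi_i(y)}{t^{i/2}}\exp\Big(-\frac{(d(x,y)+d(x,\mathbb Z^i))^2}{t}\Big).$$

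### 1.4 Method

A positive harmonic function can have unrelated sizes on different pages. On each page, however, it stays close to a single value outside a set of small relative measure. So only boundedly many of its dyadic level sets matter, however far apart the $\ell$ values are.

We combine this observation with the level-set argument of Cranston and McConnell [5]; see also Bass and Burdzy [2]. It shows that a conditioned process can neither linger near the gluing set nor travel far along it. Both bounds in Theorem 1 follow from this. The form of the theorem is a rank-$\ell$ analogue of Varopoulos' factorization of Dirichlet heat kernels [20].

## 2. Preliminaries

In Sections 2–5, the constants $c,C$ and those implied by $\lesssim$ depend only on $A$ and $\ell$. Put $\delta=\max_i\delta_i$ and $\Lambda=8A$. Write $p^U_t$ for the kernel killed on leaving $U$, and $G_Uf(x)=\mathbb E_x\int_0^{\tau_U}f(X_t)\,dt$.

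For $\lambda\ge0$, call $W$ *$\lambda$-harmonic* if $\Delta W=\lambda W$ on a manifold, or $\mathbb E_xW(X_1)=e^\lambda W(x)$ on a graph. Then $e^{-\lambda t}W(X_t)$ is a local martingale. Given a radius $R$, we write
$$L=1+R\sqrt\lambda .$$

On graphs, time integrals are sums and times are rounded up. Also on graphs, we always take $R\ge1$ and $\lambda\le\lambda_0:=16\Lambda^2\log A$.

By (VD) there is $\nu>2$ with $V_i(z,R)\lesssim(R/r)^\nu V_i(z,r)$ for $r\le R$. Following a path in (U) towards a distant point shows:
$$\text{for }z\in P_i,\ r>0\text{ there is }z'\text{ with }d(z,z')\le2Ar\text{ and }\delta_i(z')\ge r.\tag{2.1}$$

By (VD) and (PI), the parabolic Harnack inequality holds in balls contained in a page. We use three standard consequences [1, 9, 17, 19]. Let $r\le\delta_i(z)$.

- **(H1)** If $U\supset B(z,r)$, $s\ge r^2$ and $z'\in B(z,r/2)$, then $p^U_s(z,y)\lesssim p^U_{s+r^2}(z',y)$ for all $y$.
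- **(H2)** If $W\ge0$ is $\lambda$-harmonic in $B(z,r)$ and $\lambda r^2\le1$, then $W\approx W(z)$ on $B(z,r/2)$.
- **(H3)** Let $\gamma$ be a path from $z$ to $z'$ of length at most $mr$, where $m\ge1$, with $\delta_i\ge r$ on $\gamma$. Let $U$ be its open $r/2$-neighbourhood. For $z''\in B(z',r/4)$ and $t>0$ (on graphs, $t\ge2mr$),
$$p^U_t(z,z'')\ge V_i(z,r)^{-1}\exp\big(-C_m(r^2/t+t/r^2)\big).$$

On graphs $\delta_i\ge1$ on $P_i$, and a radius $r<1$ in these statements is replaced by $1$. At that scale, (H2) is replaced by the inequality $W(z')\le Ae^{\lambda}W(z)$ for neighbours $z'$ of $z$.

For $\tau=\tau_{B(o,R)}$ define
$$u^{o,R}_{i,\lambda}(x)=\mathbb E_x\big[e^{-\lambda\tau};\ \delta_i(X_\tau)\ge\kappa R\big],\qquad u_i^{o,R}=u^{o,R}_{i,0}.$$
This function is $\lambda$-harmonic in $B(o,R)$, and $\omega_i(x,R)=u_i^{x,R}(x)$.

**Lemma 2.1.** *There is $N\ge1$ such that the following hold for $0<\rho\le R$.*

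*(a) Let $W\ge0$ be $\lambda$-harmonic in $B(o,\Lambda R)$. If $z,z'\in B(o,2R)$ and $\delta_i(z),\delta_i(z')\ge\rho$, then $W(z)\le e^{CL}(R/\rho)^NW(z')$.*

*(b) If $d(o,z)\le R/2$ and $\delta_i(z)\ge\rho$, then $u^{o,R}_{i,\lambda}(z)\ge e^{-CL}(\rho/R)^N$.*

*(c) If $R'\ge2d(o,o')+4R$, then $u_i^{o,R}\lesssim(R'/R)^Nu_i^{o',R'}$ on $B(o,R)$.*

*Proof.* (a) Join $z$ to $z'$ by a path as in (U). It has length at most $4AR$ and stays in $B(o,(2A+2)R)$. At length $s$ from its nearer end,
$$\delta_i\ge\max(\rho-s,\ s/A)\ge(\rho+s)/(3A).$$
Apply (H2) along the path with radii $\min(\delta_i,R,\lambda^{-1/2})$. This takes at most $C(L+\log(R/\rho))$ steps.

(b) Write $W=u^{o,R}_{i,\lambda}$. Let $\gamma$ be a path as in (U) from $z$ to a point of $P_i$ at distance between $10R$ and $11R$. Let $z_1=\gamma(R/4)$, rounding down on graphs. The argument of (a), with radii at most $R/4$, gives $W(z)\ge e^{-CL}(\rho/R)^NW(z_1)$.

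Let $z_2$ be the first point of $\gamma$ with $d(o,z_2)\ge2R$. Between $z_1$ and $z_2$ we have $\delta_i\ge r:=R/(8A)$. So $\delta_i\ge\kappa R$ on the $r/2$-neighbourhood $U$ of this arc.

Take $t=CR^2/L$, with $C$ large enough for (H3) to apply. With probability at least $e^{-CL}$, the process from $z_1$ stays in $U$ up to time $t$ and ends in $B(z_2,r/4)$. On this event it has left $B(o,R)$ by time $t$, at a point of $U$. Since $\lambda t\lesssim L$, we get $W(z_1)\ge e^{-CL}$.

(c) Use the strong Markov property at $\tau_{B(o,R)}$, and apply (b) in $B(o',R')$ with $\rho=\kappa R$. ∎

## 3. The conditioned process near the gluing set

Fix $B=B(o,R)$. For measurable $S\subset B$ put
$$|S|=\sum_i\frac{\mu(S\cap P_i)}{V_i(o,R)}.$$
Each page is normalized by its own volume, and $|S|\lesssim1$.

**Lemma 3.1.** *There is $\theta\in(0,1)$ such that:*

*(a) $\mu(B\cap P_i\cap\{\delta_i\le\rho\})\lesssim(\rho/R)^\theta V_i(o,R)$ for $\rho>0$;*

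*(b) $G_B\mathbf 1_S\lesssim R^2|S|^\theta$;*

*(c) $\mathbb E_x\,d(x,X_{\tau_U})\lesssim R|U|^\theta$ for open $U\subset B$ and $x\in U$.*

*Proof.* Only pages meeting $B$ matter. Fix one, and write $V=V_i(o,R)$.

(a) Let $S_\rho=\{z\in P_i:\delta_i(z)\le\rho,\ d(z,B)\le\rho\}$. By (2.1), within distance $C\rho$ of each point of $S_\rho$ there is a ball of radius $\rho$ contained in $S_{C\rho}\setminus S_\rho$. Doubling and the Vitali covering lemma give $\mu(S_\rho)\lesssim\mu(S_{C\rho}\setminus S_\rho)$. Hence $\mu(S_\rho)\le(1-c)\mu(S_{C\rho})$, and we iterate up to scale $R$.

(b), (c) Put $\alpha=2/\nu$. We first prove a Faber–Krahn inequality on the page. For $f\in H^1_0(B)$ and $y=\mu(P_i\cap\{f\ne0\})/V$,
$$\int_{P_i}f^2\,d\mu\lesssim R^2y^\alpha\,\mathcal E_M(f).\tag{3.1}$$
Since $P_i$ is connected and unbounded, it satisfies reverse doubling. Together with (VD), this gives $r\lesssim Ry^{1/\nu}$ such that $V_i(z,r)\ge2yV$ for all $z\in P_i\cap B$. Then $f$ vanishes on at least half of $P_i\cap B(z,r)$. So (PI) bounds $\int_{P_i\cap B(z,r)}f^2$ by $Cr^2\mathcal E_{P_i\cap B(z,Ar)}(f)$. Summing over an $r$-net of $P_i\cap B$ gives (3.1).

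Next we use the truncation method for equations with $L^1$ data [3]. Let $g\ge0$ be bounded and supported in $U$, with $\int g\,d\mu=1$. Put
$$u=G_Ug,\qquad u_k=\min\big((u-2^k)_+,\,2^k\big)\quad(k\in\mathbb Z).$$
Then $u=\sum_k u_k$ and $\mathcal E_M(u_k)\le\mathcal E_M(u,u_k)=\int gu_k\,d\mu\le2^k$.

Let $y_k=\mu(P_i\cap\{u>2^k\})/V$ and $b_k=2^{-k}R^2/V$. Applying (3.1) to $u_k$ gives $y_{k+1}\lesssim b_ky_k^\alpha$. Since $y_k\lesssim1$, two applications give $y_k\lesssim b_k^{1+\alpha}$. Therefore
$$2^k\mu(S\cap P_i\cap\{u>2^k\})\lesssim R^2\min\big(|S|/b_k,\ b_k^\alpha\big).$$
Sum the square roots over $k$ and $i$. For $\theta\le\alpha/(2+2\alpha)$ this gives
$$\sum_k\big(2^k\mu(S\cap\{u>2^k\})\big)^{1/2}\lesssim R|S|^\theta.\tag{3.2}$$

With $U=B$, (3.2) gives $\int g\,G_B\mathbf 1_S\,d\mu=\int_Su\,d\mu\lesssim R^2|S|^{\theta}$. Letting $g\mu$ tend to a point mass proves (b).

With $S=U$, (3.2) and Cauchy–Schwarz give
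$$\int|\nabla u|\le\sum_k\int|\nabla u_k|\lesssim R|U|^\theta.$$
On graphs, $\int|\nabla u|$ means $\sum\mu_{xy}|u(x)-u(y)|$. If $\varphi$ is smooth and 2-Lipschitz, Dynkin's formula gives
$$\int g(z)\big(\mathbb E_z\varphi(X_{\tau_U})-\varphi(z)\big)d\mu(z)=-\mathcal E_M(u,\varphi)\lesssim R|U|^\theta.$$
Let $g\mu$ tend to the point mass at $x$, and let $\varphi$ approximate $d(x,\cdot)$ locally uniformly. This proves (c). ∎

The next lemma is the key estimate.

**Lemma 3.2.** *There is $\beta\in(0,1)$ with the following property. Let $W>0$ be $\lambda$-harmonic in $B(o,\Lambda R)$, let $0<\rho\le R$, and put $Z=B\cap\{\delta<\rho\}$. Then for $x\in B$,*
$$\mathbb E_x\int_0^{\tau_B}e^{-\lambda t}W(X_t)\mathbf 1_Z(X_t)\,dt\lesssim LR^2(\rho/R)^\beta\,W(x).\tag{3.3}$$
*If $\lambda=0$, then also*
$$\mathbb E_x\big[W(X_{\tau_Z})\,d(x,X_{\tau_Z})\big]\lesssim R(\rho/R)^\beta\,W(x).\tag{3.4}$$

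*Proof.* Let $Z_k=Z\cap\{2^k\le W<2^{k+1}\}$. For each page meeting $B$, use (2.1) to choose $z_i\in B(o,2R)$ with $\delta_i(z_i)\ge R/(2A)$. Put $k_i=\log_2W(z_i)$. By Lemma 2.1(a),
$$\delta_i\le R\,2^{-(|k-k_i|-CL)/N}\quad\text{on }Z_k\cap P_i.$$
So Lemma 3.1(a) gives, with $\beta=\theta^2/2$,
$$\sum_k|Z_k|^\theta\lesssim\sum_i\sum_k\min\big(\rho/R,\ 2^{-(|k-k_i|-CL)/N}\big)^{\theta^2}\lesssim L(\rho/R)^\beta.\tag{3.5}$$
This bound does not depend on the numbers $k_i$.

Let $\zeta_k$ be the hitting time of $\{W\ge2^k\}$. By optional stopping,
$$\mathbb E_x[e^{-\lambda\zeta_k};\ \zeta_k<\tau_B]\le2^{-k}W(x).$$
By the strong Markov property and Lemma 3.1(b), the contribution of $Z_k$ to the left side of (3.3) is at most $C\,2^{k+1}\cdot2^{-k}W(x)\cdot R^2|Z_k|^\theta$. Summing with (3.5) proves (3.3).

Now let $\lambda=0$. Put $T_0=0$ and $Y_n=W(X_{T_n})$. Let $T_{n+1}$ be the first time $t\ge T_n$ at which $X_t\notin Z\cap\{Y_n/2<W<2Y_n\}$. Then $T_n=\tau_Z$ for large $n$, the sequence $Y_n$ is a bounded martingale, and $Y_{n+1}\lesssim Y_n$.

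Let $N_k$ be the number of $n$ with $T_n<\tau_Z$ and $2^k\le Y_n<2^{k+1}$. We claim that
$$\mathbb E_xN_k\lesssim2^{-k}W(x).\tag{3.6}$$
Take $\phi(y)=1-\exp(-2^{-k}y)$ and
$$D_n=\phi(Y_n)+\phi'(Y_n)(Y_{n+1}-Y_n)-\phi(Y_{n+1}).$$
Then $D_n\ge0$ by concavity, and $\sum_n\mathbb E_xD_n\le\phi(Y_0)\le2^{-k}W(x)$. If $n$ is counted by $N_k$ and $T_{n+1}<\tau_Z$, then $Y_{n+1}\notin(Y_n/2,2Y_n)$, so $D_n\ge c$. Thus $N_k\le C\sum_nD_n+\mathbf 1_{\{\zeta_k<\tau_B\}}$, which proves (3.6).

By the triangle inequality, the martingale property and Lemma 3.1(c), the left side of (3.4) is at most
$$\sum_n\mathbb E_x\big[Y_{n+1}\,d(X_{T_n},X_{T_{n+1}})\big]\lesssim\sum_k2^kR\,|Z_{k-1}\cup Z_k\cup Z_{k+1}|^\theta\,\mathbb E_xN_k.$$
Now apply (3.6) and (3.5). ∎

## 4. The upper bound

Let $W>0$ be harmonic in $B(z,\Lambda s)$, and let $T$ be the exit time from $B(z,s)\cap\{\delta<\varepsilon s\}$. If $\delta(X_T)<\varepsilon s$, then $d(z,X_T)\ge s$. So (3.4) gives a constant $\varepsilon\in(0,1)$ for which
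$$\mathbb E_z\big[W(X_T);\ \delta(X_T)\ge\varepsilon s\big]\ge\tfrac12W(z).\tag{4.1}$$
Taking $W=1$ and $s=R/4$, and using Lemma 2.1(b), we obtain
$$\sum_i\omega_i(x,R)\gtrsim1\qquad(R\ge4).\tag{4.2}$$

**Lemma 4.1.** *If $W>0$ is harmonic in $B(x,2r)$ and $\tau=\tau_{B(x,r)}$, then*
$$\mathbb E_x[W(X_\tau);\ \tau\le t]\lesssim e^{-cr^2/t}\,W(x).$$

*Proof.* Consider the setting of (4.1), and suppose $\delta(X_T)\ge\varepsilon s$. By (H3), with probability at least $c$ the process stays in $B(X_T,\varepsilon s/2)$ for a further time $2s^2$. By (H2), $W\gtrsim W(X_T)$ on that ball. With $\tau'=\tau_{B(z,3s)}$, optional stopping therefore gives $\mathbb E_z[W(X_{\tau'});\tau'\ge s^2]\gtrsim W(z)$. Hence, for some $c_1\in(0,1)$,
$$\mathbb E_z\big[e^{-\tau'/s^2}W(X_{\tau'})\big]\le e^{-c_1}W(z).$$

Starting at $x$, apply this to $n=\lfloor r/(\Lambda s)\rfloor$ successive exits from balls of radius $3s$. Each exit moves the process by less than $4s$, so all the balls of radius $\Lambda s$ involved lie in $B(x,r)$. We get
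$$\mathbb E_x[W(X_\tau);\ \tau\le t]\le e^{t/s^2-c_1n}\,W(x).$$
Choose $s=2\Lambda t/(c_1r)$. On graphs we may assume $t\ge r$, since otherwise the left side is zero; then $s\ge1$, as required. ∎

**Lemma 4.2.** *Let $B=B(o,R)$ and $u_i=u_i^{o,\Lambda R}$. Put $q(x,y)=\sum_iu_i(x)u_i(y)/V_i(o,R)$, summing over the pages that meet $B$. There is a constant $N_1$ such that*
$$p_t^B(x,y)\lesssim(R^2/t)^{N_1}q(x,y)\qquad(x,y\in B,\ 0<t\le R^2).$$

*Proof.* Fix $y$ and put $W=q(\cdot,y)$. It is harmonic in $B(o,\Lambda R)$, and positive there by (2.1) and Lemma 2.1(b).

Let $z\in B$ with $\delta_i(z)\ge\rho$, where $\rho\le R$, and let $s\ge\rho^2$. Apply (H1) with $U=B(o,2R)$ and average over $z'$:
$$p^B_s(z,y)\lesssim V_i(z,\rho/2)^{-1}\,\mathbb P_y\big(X_{s+\rho^2}\in B(z,\rho/2),\ s+\rho^2<\tau_U\big).$$
By Lemma 2.1(b), $u_i\gtrsim(\rho/R)^N$ on $B(z,\rho/2)$. So the probability is at most $C(R/\rho)^Nu_i(y)$, and also $1\lesssim(R/\rho)^Nu_i(z)$. With $N_0=2N+\nu$ we obtain
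$$p_s^B(z,y)\lesssim(R/\rho)^{N_0}W(z)\qquad(\delta(z)\ge\rho,\ s\ge\rho^2).\tag{4.3}$$

Let $m(t)=\sup_{z\in B}p_t^B(z,y)/W(z)$. It is non-increasing, because $W$ is harmonic. Put $s=t/2$; on graphs take $s=\lfloor t/2\rfloor$ and $t\ge2$. Then
$$p_t^B(x,y)=\frac1s\int_0^s\mathbb E_x\big[p^B_{t-v}(X_v,y);\ v<\tau_B\big]\,dv.$$
Use (4.3) where $\delta(X_v)\ge\rho$, and (3.3) elsewhere. For $\rho^2\le s$ this gives
$$m(t)\le C(R/\rho)^{N_0}+C\,\frac{R^2}s\,(\rho/R)^\beta\,m(s).$$
Choose $\rho=R(\eta s/R^2)^{1/\beta}$ with $\eta\in(0,1)$, so that $\rho^2\le s$. With $N_1=N_0/\beta$,
$$m(t)\le C_\eta(R^2/t)^{N_1}+C\eta\,m(s).$$

The number $m^*=\sup_{0<t\le R^2}(t/R^2)^{N_1}m(t)$ is finite. On a manifold of dimension $n$, this is because $p_t=O(t^{-n/2})$ on compact sets as $t\to0$, and $n\le\nu\le N_1$. On a graph it is clear, and (4.3) with $\rho=1$ covers the remaining time $t=1$.

Hence $m^*\le C_\eta+C3^{N_1}\eta\,m^*$. Taking $\eta$ small finishes the proof. ∎

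**Proof of the upper bound in Theorem 1.** On graphs $p_t\le Ap_{t+1}$, so we may assume $t$ is even. Put
$$R_0=\sqrt t\vee d(x,y),\qquad R_k=2^kR_0,\qquad B_k=B(x,2R_k).$$
Let $q_k$ be the function of Lemma 4.2 for $B_k$.

Let $r=R_k/2$, $f=p_{t/2}^{B(x,r)}(x,\cdot)$ and $g=p_{t/2}^{B(y,r)}(y,\cdot)$. By the semigroup property,
$$p_t^{B_k}(x,y)\le\int fg\,d\mu+I(x,y)+I(y,x),$$
where
$$I(x,y)=\mathbb E_x\big[p^{B_k}_{t/2}(X_{t/2},y);\ \tau_{B(x,r)}\le t/2<\tau_{B_k}\big].$$
Apply Lemma 4.2, then optional stopping, then Lemma 4.1 with $W=q_k(\cdot,y)$. This gives
$$I(x,y)\lesssim(R_k^2/t)^{N_1}e^{-cR_k^2/t}\,q_k(x,y).$$
The same bound holds for $I(y,x)$, since $q_k$ is symmetric.

For $k\ge1$ we have $\int fg\,d\mu\le p_t^{B_{k-1}}(x,y)$. For $k=0$ the integral vanishes if $d(x,y)>\sqrt t$. Otherwise $R_0^2=t$, and we bound $p_t^{B_0}$ directly by Lemma 4.2. Since $p_t^{B_k}\to p_t$,
$$p_t(x,y)\lesssim\sum_{k\ge0}(R_k^2/t)^{N_1}e^{-cR_k^2/t}\,q_k(x,y).$$
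By Lemma 2.1(c) and doubling,
$$q_k(x,y)\lesssim\sum_i\frac{\omega_i(x,R)\,\omega_i(y,R)}{V_i(x,R)}\qquad\text{with }R=16\Lambda R_k.$$
Half of the exponential factor makes the series converge, and the upper bound follows. ∎

## 5. The lower bound

We must show that the process can cross several pages quickly at only a Gaussian cost. The next lemma gives this in the form of a Laplace transform.

**Lemma 5.1.** *Let $\lambda>0$, let $W>0$ be $\lambda$-harmonic in $B(o,\Lambda R)$, and let $B=B(o,R)$. Then*
$$\mathbb E_xW(X_{\tau_B})\le e^{CL}\,W(x)\qquad(x\in B).$$

*Proof.* Put $\rho=R(\eta L^{-3})^{1/\beta}$, with $\eta$ a small constant. Then $(R/\rho)^N\le e^{CL}$. Let
$$D_j=B\cap\{\delta_j\ge\rho\},\qquad U_j=B\setminus\bigcup_{k>j}D_k.$$
So $U_0=B\cap\{\delta<\rho\}$ and $U_\ell=B$. We show by induction on $j$ that
$$G_{U_j}W\le\lambda^{-1}e^{CL}\,W\quad\text{on }B.\tag{5.1}$$
The constant grows at each of the $\ell$ steps. By Dynkin's formula, (5.1) implies
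$$\mathbb E_xW(X_{\tau_{U_j}})\le W(x)+C\lambda\,G_{U_j}W(x)\le e^{CL}W(x).\tag{5.2}$$
For $j=\ell$ this is the lemma.

*The case $j=0$.* The function $t\mapsto\mathbb E_x[e^{-\lambda t}W(X_t);\,t<\tau_{U_0}]$ is non-increasing. By (3.3), its integral is at most $C\eta\lambda^{-1}W(x)$. So for $t_0=1/\lambda$ and small $\eta$,
$$\mathbb E_x[W(X_{t_0});\ t_0<\tau_{U_0}]\le W(x)/2.$$
Summing over successive time intervals of length $t_0$ gives $G_{U_0}W\le2t_0e^{\lambda t_0}W\lesssim\lambda^{-1}W$.

*From $j-1$ to $j$.* Let $F=G_{U_j}W$ and $m=\sup_{D_j}F$, which is finite. The strong Markov property gives
$$F(x)=G_{U_{j-1}}W(x)+\mathbb E_xF(X_{\tau_{U_{j-1}}}).\tag{5.3}$$
The exit point lies in $D_j$ or outside $U_j$, where $F=0$. So $F\le\lambda^{-1}e^{CL}W+m$ on $B$.

Let $z\in D_j$. Lemma 2.1(b), applied in $B(o,2R)$, gives $\mathbb E_ze^{-\lambda\tau_B}\ge2q$ with $q=e^{-CL}$. Hence $\mathbb P_z(\tau_B\le T)\ge q$ for $T=\lambda^{-1}\log(1/q)$, and $\lambda T\lesssim L$. By the Markov property at time $T$,
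$$F(z)\le Te^{\lambda T}W(z)+\lambda^{-1}e^{CL}e^{\lambda T}W(z)+(1-q)m.$$
Taking the supremum over $z$ gives $m\le\lambda^{-1}e^{CL}\sup_{D_j}W$. By Lemma 2.1(a), it follows that $F\le\lambda^{-1}e^{CL}W$ on $D_j$. Insert this in (5.3) and use (5.2) for $j-1$. This proves (5.1) for $j$. ∎

**Proof of the lower bound in Theorem 1.** Fix $i$ and a large constant $b$. The constants $C$ below do not depend on $b$. For $R\ge\sqrt t\vee d(x,y)$ let
$$\Phi(R)=e^{-bR^2/t}\,\frac{\omega_i(x,R)\,\omega_i(y,R)}{V_i(x,R)}.$$
This function is bounded, and we may assume it is not identically zero. Choose $R$ with $\Phi(R)\ge\frac12\sup\Phi$, and put $a=R^2/t\ge1$. It suffices to prove $p_t(x,y)\ge\Phi(R)$.

First suppose $M$ is a graph and $ba\ge2t\log A$. Following a geodesic and then waiting gives $p_t(x,y)\ge A^{-t}/\mu(y)$. Since $\omega_i(x,R)>0$, we have $d(x_i,y)\le3R$, so $V_i(x,R)\ge A^{-3R}\mu(y)$. For $b\ge18\log A$, the assumption implies $A^{-t-3R}\ge e^{-ba}$, and we are done.

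So on graphs we may assume $ba<2t\log A$. In particular, $R/t$ is small when $b$ is large.

The inequality $\Phi(\Lambda R)\le2\Phi(R)$, doubling, and Lemma 2.1(c) for $y$ give
$$\omega_i(x,\Lambda R)\le Ce^{b\Lambda^2a}\,\omega_i(x,R).\tag{5.4}$$
Take $\lambda=8b\Lambda^2a/t$. Then $L\le C\sqrt b\,a$, and on graphs $\lambda\le\lambda_0$.

Let $W=u^{x,\Lambda R}_{i,\lambda}$. By Lemma 2.1(b), $W\ge e^{-CL}$ at the exit points counted by $\omega_i(x,R)$. So Lemma 5.1 gives
$$\omega_i(x,R)\le e^{CL}\,\mathbb E_xW(X_{\tau_{B(x,R)}})\le e^{CL}W(x).$$
Let $F_x$ be the event that the process leaves $B(x,\Lambda R)$ by time $t/4$, at a point where $\delta_i\ge\kappa\Lambda R$. By the definition of $W$ and (5.4),
$$e^{-C\sqrt b\,a}\,\omega_i(x,R)\le W(x)\le\mathbb P_x(F_x)+e^{-\lambda t/4}\omega_i(x,\Lambda R)\le\mathbb P_x(F_x)+Ce^{-b\Lambda^2a}\omega_i(x,R).$$
For large $b$ the last term is absorbed, so $\mathbb P_x(F_x)\ge e^{-C\sqrt b\,a}\omega_i(x,R)$. The same holds for $y$.

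Let $z$ and $z'$ be exit points allowed by $F_x$ and $F_y$. By (U), they are joined by a path of length at most $CR$ on which $\delta_i\ge cR$. By (H3),
$$p_s(z,z')\ge e^{-Ca}/V_i(x,R)\qquad(t/2\le s\le t).$$
On graphs, (H3) applies because $R/t$ is small.

Now use the strong Markov property from $x$, the symmetry of the kernel, and the strong Markov property from $y$:
$$p_t(x,y)\ge\mathbb P_x(F_x)\,\mathbb P_y(F_y)\,\frac{e^{-Ca}}{V_i(x,R)}\ge e^{-C\sqrt b\,a}\,\frac{\omega_i(x,R)\,\omega_i(y,R)}{V_i(x,R)}.$$
For large $b$ this is at least $\Phi(R)$. ∎

## 6. Manifolds with ends

From now on, constants may depend on the space. For functions of $R\ge1$, write $f\simeq g$ if, for every sufficiently large constant $a$, both $f(R)\lesssim g(aR)$ and $g(R)\lesssim f(aR)$. If $\omega_i(x,\cdot)\simeq\tilde\omega_i(x,\cdot)$ uniformly in $x$, then Theorem 1 holds for $t\ge1$ with $\tilde\omega_i$ in place of $\omega_i$.

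In Theorems 2 and 3 it suffices to prove this relation for $R\ge C|x|$. Indeed, for $R\le|x|/C$ both functions are the indicator of the page containing $x$. For that page, both are $\gtrsim1$ at all scales $R\lesssim|x|$. In the remaining range $R\approx|x|$, enlarging $R$ by a large constant factor decreases either function by at most a constant factor; for $\omega_i$ this is Lemma 2.1(c).

**Proof of Theorem 2.** For $t\le1$, both sides of (1.1) are comparable to $t^{-\dim M/2}$. If $M$ is non-parabolic, then $\min_iH_i\approx1$ and (1.1) is [15, Cor. 6.8]. Otherwise every end is parabolic, so every end satisfies RCA.

It therefore suffices to prove the second assertion. That assertion gives $\tilde\omega_i(o,R)\approx H(R)/H_i(R)$. Since $H_i$ and $V_i$ are increasing and doubling, (1.1) follows.

*The pages.* Write $M=K\sqcup E_1\sqcup\dots\sqcup E_\ell$, where $E_i$ is isometric to the complement of a compact set in $M_i$. We may take $K$ to be a smooth compact connected domain. Let $K'$ be another such domain with $K$ in its interior, and put $P_i=K'\cup E_i$.

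To check (U), let $x,y\in P_i$ with $|x|\le|y|$.

- If $|y|$ is bounded, use the fact that smooth compact domains are uniform.
- If $|y|$ is large and $d(x,y)\le|y|/4$, use a geodesic.
- Otherwise, follow a geodesic of $M_i$ from $y$ towards $o_i$ until it reaches the sphere through $x$, and then join it to $x$ using RCA. Covering the annulus by boundedly many balls of radius $c|x|$ shows that this last part can be taken of length $\lesssim|x|$. If $|x|$ is bounded, stop at a fixed large sphere and finish as in the first case.

The page $P_i$ has compact smooth boundary and agrees with $M_i$ outside a compact set. So (VD) and (PI) hold at small scales, and they pass from $M_i$ to $P_i$ by rough isometry [4]. Thus Theorem 1 applies.

*The exit probabilities.* Let $B=B(o,R)$ with $R\ge C|x|$. Write $G_B(\cdot,\cdot)$ for its Green function, and let $u_i=u_i^{o,R}$. For large $R$, $u_i$ is the probability of leaving $B$ through $E_i$, so $\sum_iu_i=1$. By Lemma 2.1(c), $\omega_i(x,R)\simeq u_i^{o,R}(x)$.

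There is a positive harmonic function $h_i$ on $E_i$ that vanishes on $\partial E_i$ and satisfies $h_i(z)\approx H_i(|z|)$ for large $|z|$. For parabolic ends see [14]; for non-parabolic ends take the probability of never hitting $K$. Extend $h_i$ by zero. Then $\Delta h_i$ is a nonzero finite positive measure on $\partial E_i$.

Fix a large $r_0$ with $K\subset B(o,r_0/2)$. Green's formula and the local Harnack inequality give
$$H_i(R)\,u_i(x)\approx\mathbb E_xh_i(X_{\tau_B})\approx h_i(x)+G_B(x,o)\qquad(d(o,x)\ge r_0).\tag{6.1}$$
On the sphere $d(o,x)=r_0$ we have $h_i(x)\lesssim1\lesssim G_B(x,o)$. Divide (6.1) by $H_i(R)$ and sum over $i$. This gives $G_B(x,o)\approx H(R)$ on that sphere. By the maximum principle, $u_i\approx H(R)/H_i(R)$ inside it, as required.

For $x\in E_j$ outside the sphere, the strong Markov property gives $G_B(x,o)\approx H(R)\,\psi$. Here $\psi$ is the probability of reaching the sphere before leaving $B$, which can be computed in $M_j$.

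On the Harnack manifold $M_j$, the Green function of $B(o_j,R)$ with pole $o_j$ is comparable to $\int_r^Rs\,ds/V_j(s)$ at distance $r\le R/C$. This follows by integrating the standard bounds for the killed heat kernel [17]. By the maximum principle,
$$\psi\approx H_j(R)^{-1}\int_{|x|}^{2R}\frac{s\,ds}{V_j(s)}.$$
Inserting this in (6.1) gives $u_i(x)\approx\tilde\omega_i(x,R)$. ∎

## 7. Books and the cross

We use the following results of Gyrya and Saloff-Coste [16] and Houston-Edwards [18], as stated for graphs in [6, §3.1].

Let $\Gamma$ be a proper infinite uniform subgraph of a Harnack graph, with profile $h$. Then $\Gamma$ with conductances $h(x)h(y)\mu_{xy}$ and measure $h^2\mu$ is a Harnack graph. Moreover, let $z,z_r\in\Gamma$ satisfy $d(z,z_r)\lesssim r$ and $d(z_r,\Gamma^c)\gtrsim r$. Then the volume function $V^h$ of this graph and the profile satisfy
$$\max_{B(z,r)}h\approx h(z_r),\qquad V^h(z,r)\approx h(z_r)^2\,\mu(\Gamma\cap B(z,r)).\tag{7.1}$$

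The standard Green function bounds for balls in a Harnack graph [1, 17] now give, for $x,z\in\Gamma$ with $d(x,z)<R$,
$$G_{\Gamma\cap B(x,R)}(x,z)\lesssim h(x)h(z)\int_{1+d(x,z)}^{4R}\frac{s\,ds}{V^h(x,s)}\lesssim G_{\Gamma\cap B(x,CR)}(x,z).\tag{7.2}$$

We apply this to $\Gamma=\Gamma_i\subset P_i$. By (7.1) and (7.2), the walk from $z\in\Gamma_i$ spends expected time $\gtrsim R^2h_i(z)/h_i(z_R)$ in $B(z_R,cR)$ before leaving $B(z,CR)$. By Lemma 3.1(b), this time is at most $CR^2$ times the probability of hitting $B(z_R,cR)$ before that exit. So Lemma 2.1(b) gives, for every large constant $a$,
$$h_i(z)\lesssim h_i(z_R)\,u_i^{x,aR}(z)\qquad(z\in\Gamma_i\cap B(x,2R)).\tag{7.3}$$

**Proof of Theorem 3.** The pages $P_i=\{z:d(z,\Gamma_i)\le D\}$ cover $M$. Let $R\ge C|x|$ and $\tau=\tau_{B(x,R)}$.

Since $\ell\ge2$, an exit point with $\delta_i\ge\kappa R$ lies in $\Gamma_i$, at distance $\gtrsim R$ from $K$. By (7.1), $h_i\approx H_i(x,R)$ at such a point. Together with (7.3) and Dynkin's formula, this gives
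$$H_i(x,R)\,\omega_i(x,R)\simeq\mathbb E_xh_i(X_\tau)=h_i(x)+\sum_{v\in K}G_{B(x,R)}(x,v)\,\sigma_i(v),$$
where $\sigma_i(v)=\sum_z\mu_{vz}h_i(z)$.

By balance, $\sigma_i\lesssim\sigma$. Also, within distance $D$ of each $v\in K$ there is $v'\in K$ with $\sigma_i(v')\gtrsim\sigma(v)$, and $G_{B(x,2R)}(x,v')\gtrsim G_{B(x,R)}(x,v)$. So we may replace $\sigma_i$ by $\sigma$:
$$\omega_i(x,R)\simeq\frac{h_i(x)+g(x,R)}{H_i(x,R)},\qquad g(x,R)=\sum_{v\in K}G_{B(x,R)}(x,v)\,\sigma(v).\tag{7.4}$$

Let $x\in K$, so that $h_i(x)=0$. The bounds $\omega_i\le1$ give $g\lesssim H$, and (4.2) gives $g\gtrsim H$. Thus $g(x,R)\approx H(x,R)$ on $K$ for large $R$.

Let $x\in\Gamma_j$. The strong Markov property gives $g(x,R)\simeq H(x,R)\psi(x,R)$, where
$$\psi(x,R)=\sum_{v\in K\cap B(x,R)}\ \sum_{z\in\Gamma_j}G_{\Gamma_j\cap B(x,R)}(x,z)\,\mu_{zv}$$
is the probability of hitting $K$ before leaving $B(x,R)$. Insert (7.2) and (7.1), replace $\sigma_j$ by $\sigma$ as above, and exchange the sum and the integral. This gives $\psi\simeq\Psi$, a localized form of the hitting estimate in [6].

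Now (7.4) reads $\omega_i\simeq\tilde\omega_i$. Formula (1.2) follows because $H_i$ and $V_i$ are doubling. ∎

**Proof of Theorem 4.** The three lattices are pages. Put $K=L_1\cup L_2$, $\Gamma_i=\mathbb Z^i\setminus K$ and $\langle x,v\rangle=1+d(x,v)$. Each $\Gamma_i$ is uniformly $S$-transient, so $h_i\approx1$ by [6].

By (7.2), the walk from $x\in\Gamma_i$ first hits $K$ at $v\in K\cap\mathbb Z^i$ with probability
$$\approx\langle x,v\rangle^{2-i}.\tag{7.5}$$
The lower bound still holds if the walk must stay within distance $C\langle x,v\rangle$ of $x$.

Let $\pi_i(x)$ be the probability of ever hitting $\mathbb Z^i$. We claim $\pi_i\approx\psi_i$.

Theorem 1 and $\omega_i\le1$ give $p_t(x,y)\lesssim t^{-2}e^{-cd(x,y)^2/t}$. So the Green function of $M$ is $\lesssim\langle x,y\rangle^{-2}$. By (7.5), from $u\in L_1\setminus\{0\}$ the next visit to $K$ lies in $L_2$ with probability $\lesssim\langle u,0\rangle^{-2}$. Decompose at the last visit to $K$ before $L_2$ is hit:
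$$\pi_6(v)\lesssim\sum_{u\in L_1}\langle v,u\rangle^{-2}\langle u,0\rangle^{-2}\lesssim\langle v,0\rangle^{-2}\qquad(v\in L_1).$$
In the same way, $\pi_4(v)\lesssim\langle v,0\rangle^{-2}$ for $v\in L_2$. Summing these bounds against (7.5) gives $\pi_i\lesssim\psi_i$ everywhere. For example, for $x\in\mathbb Z^6$,
$$\pi_4(x)\lesssim\sum_{v\in L_2}\langle x,v\rangle^{-4}\langle v,0\rangle^{-2}\approx a_1^{-2}a_2^{-3}+a_1^{-4}.$$

For the lower bounds, every term in the table except one comes from a single application of (7.5): the walk goes directly to the relevant axis or to the origin. The exception is $a_1^{-2}a_2^{-3}$. For it, the walk first hits $L_2$ within distance $Ca_2$ of $x$, and then reaches $L_1$ through $\Gamma_5$. All these routes stay within distance $C(1+d(x,\mathbb Z^i))$ of $x$.

Together with (7.3), this gives $\omega_i(x,R)\gtrsim\psi_i(x)$ for $R\ge C(1+d(x,\mathbb Z^i))$. Conversely $\omega_i(x,R)\le\pi_i(x)$, and $\omega_i(x,R)=0$ if $2R<d(x,\mathbb Z^i)$. Since $V_i(x,R)\approx R^i$, Theorem 1 gives the stated estimate. ∎

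## References

1. M. T. Barlow, *Random Walks and Heat Kernels on Graphs*, Cambridge Univ. Press, 2017.
2. R. F. Bass, K. Burdzy, Lifetimes of conditioned diffusions, *Probab. Theory Related Fields* 91 (1992).
3. L. Boccardo, T. Gallouët, Non-linear elliptic and parabolic equations involving measure data, *J. Funct. Anal.* 87 (1989).
4. T. Coulhon, L. Saloff-Coste, Variétés riemanniennes isométriques à l'infini, *Rev. Mat. Iberoam.* 11 (1995).
5. M. Cranston, T. R. McConnell, The lifetime of conditioned Brownian motion, *Z. Wahrsch. Verw. Gebiete* 65 (1983).
6. E. Dautenhahn, L. Saloff-Coste, Hitting probabilities and uniformly $S$-transient subgraphs, arXiv preprint, 2023.
7. E. Dautenhahn, L. Saloff-Coste, Faber–Krahn inequality and heat kernel estimates on glued graphs, arXiv:2503.19256.
8. E. Dautenhahn, L. Saloff-Coste, Heat kernel estimates on book-like graphs, arXiv:2603.04617.
9. T. Delmotte, Parabolic Harnack inequality and estimates of Markov chains on graphs, *Rev. Mat. Iberoam.* 15 (1999).
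10. A. Grigor'yan, S. Ishiwata, Heat kernel estimates on a connected sum of two copies of $\mathbb R^n$ along a surface of revolution, *Global and Stochastic Analysis* 2 (2012).
11. A. Grigor'yan, S. Ishiwata, L. Saloff-Coste, Heat kernel estimates on connected sums of parabolic manifolds, arXiv:1608.01596.
12. A. Grigor'yan, S. Ishiwata, L. Saloff-Coste, Geometric analysis on manifolds with ends, arXiv:2007.15834.
13. A. Grigor'yan, S. Ishiwata, L. Saloff-Coste, Poincaré constant on manifolds with ends, arXiv:2205.06100.
14. A. Grigor'yan, L. Saloff-Coste, Dirichlet heat kernel in the exterior of a compact set, *Comm. Pure Appl. Math.* 55 (2002).
15. A. Grigor'yan, L. Saloff-Coste, Heat kernel on manifolds with ends, *Ann. Inst. Fourier* 59 (2009).
16. P. Gyrya, L. Saloff-Coste, *Neumann and Dirichlet Heat Kernels in Inner Uniform Domains*, Astérisque 336 (2011).
17. W. Hebisch, L. Saloff-Coste, On the relation between elliptic and parabolic Harnack inequalities, *Ann. Inst. Fourier* 51 (2001).
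18. K. Houston-Edwards, *Discrete Heat Kernel Estimates in Inner Uniform Domains*, Ph.D. thesis, Cornell University, 2018.
19. L. Saloff-Coste, *Aspects of Sobolev-Type Inequalities*, Cambridge Univ. Press, 2002.
20. N. Th. Varopoulos, Gaussian estimates in Lipschitz domains, *Canad. J. Math.* 55 (2003).
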